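\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\mathrel{\not\leftrightarrow}}

\title{The density at criticality for long-range percolation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

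\begin{document}
\maketitle

\begin{abstract}
Pei proved that long-range percolation on $\Z^d$, $d\ge2$, has no infinite cluster at criticality when
the kernel $J$ decays fast enough. We study the critical density $\theta(\beta_c)$ in the remaining
dimension $d=1$. Let $\kappa=\liminf_n(\log n)^{-1}\sum_{x\ge1}\min(x,n)J(x)$. For every summable
symmetric kernel whose support generates $\Z$ and for which $0<\kappa<\infty$, we prove that
\[
\theta(\beta_c)=(\beta_c\kappa)^{-1/2}.
\]
No monotonicity, positivity or regularity of $J$ is assumed. When $\kappa=0$ there is no transition.
When $\kappa=\infty$ the formula predicts a continuous transition, and we prove this under either of two
conditions on the tail of $J$. One of them covers all regularly varying tails of negative index, and the
other is a strengthened form of Pei's tail condition. The main tools are the gluing inequality
conjectured by Kozma and Nitzan and the separation inequality of Wu and Yang.
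\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The model and the main result}

A \emph{kernel} is a summable function $J:\Z\to[0,\infty)$ with $J(0)=0$ and $J(-x)=J(x)$. Given
$\beta>0$, open each pair $\{x,y\}$ with probability $1-e^{-\beta J(x-y)}$, independently of the others.
Let $\theta(\beta)$ be the probability that the cluster of $0$ is infinite, and let
$\beta_c=\inf\{\beta:\theta(\beta)>0\}$.

For the same model on $\Z^d$ with $d\ge2$, Pei~\cite{Pei} showed that $\theta(\beta_c)=0$ if $J$ has the
symmetries of the lattice, is positive on nearest neighbours, and satisfies
$\liminf_nn^d\sum_{\|x\|>n}J(x)=0$. Our aim is to find what replaces this theorem when $d=1$. Put
\[
T(n)=\sum_{x>n}J(x),\qquad \Phi(n)=\sum_{x\ge1}\min(x,n)J(x)=\int_0^nT(s)\,ds,\qquad
\kappa=\liminf_{n\to\infty}\frac{\Phi(n)}{\log n}.
\]
Thus $2\Phi(n)$ is the total weight of the pairs leaving an interval of $n$ points. We shall refer to
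three conditions.
\begin{itemize}
\item[(Irr)] The support of $J$ generates $\Z$.
\item[(Dec)] For some integer $K$ we have $T(Kn)\le T(n)/2$ for all large $n$.
\item[(Gap)] $\liminf_{n\to\infty}nT(n)\Phi(n)^k=0$ for every $k$.
\end{itemize}
The first is only a normalization, since one can always pass to the subgroup generated by the support.

\begin{theorem}\label{thm:main}
Let $J$ satisfy \textup{(Irr)}. Then $\beta_c>0$, and $\beta_c<\infty$ if and only if $\kappa>0$.
\begin{enumerate}
\item[(a)] If $0<\kappa<\infty$, then $\theta(\beta_c)=(\beta_c\kappa)^{-1/2}$.
\item[(b)] If $\kappa=\infty$ and $J$ satisfies \textup{(Dec)} or \textup{(Gap)}, then $\theta(\beta_c)=0$.
\end{enumerate}
\end{theorem}

In dimension $d\ge2$ the boundary weight of a set grows like a power of its volume, so Pei's theorem can
be read as the formula in (a) with $\kappa=\infty$. On the line we obtain the following special cases.

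\begin{corollary}\label{cor:cont}
Let $J$ satisfy \textup{(Irr)} and $\beta_c<\infty$, and let $T$ be comparable to a regularly varying
function of negative index. Then $\theta(\beta_c)=0$ if and only if $\Phi(n)/\log n\to\infty$. In
particular, the transition is continuous when $J(x)\asymp|x|^{-2}\ell(|x|)$ for a slowly varying function
$\ell$ tending to infinity, however slowly.
\end{corollary}

\begin{corollary}\label{cor:jump}
If $J$ satisfies \textup{(Irr)} and $nT(n)\to B\in(0,\infty)$, then $\beta_cB\,\theta(\beta_c)^2=1$. For
the kernel with $J(\pm k!)=\log(k+1)/k!$, $k\ge1$, and $J=0$ elsewhere, we have $\beta_c\theta(\beta_c)^2=1$.
\end{corollary}

The last kernel has $J(1)>0$ and $\liminf_nnT(n)=0$. It therefore meets every hypothesis of~\cite{Pei}
other than $d\ge2$, and its transition is discontinuous. We expect (b) to hold for all kernels with
$\kappa=\infty$, but we have not proved this; see Remark~\ref{rem:open}.

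\subsection{Earlier results}

For $x^2J(x)\to B\in(0,\infty)$, Newman and Schulman~\cite{NS} showed that there is a transition.
Aizenman and Newman~\cite{AN} showed that $\beta B\theta(\beta)^2\ge1$ whenever $\theta(\beta)>0$. Short
proofs of both facts are in~\cite{DGT}. Imbrie and Newman~\cite{IN} asked whether equality holds at the
critical point. The results closest to ours are these.
\begin{itemize}
\item Berger~\cite{Berger} proved that $\theta(\beta_c)=0$ when $J(x)\ge c|x|^{-s}$ for some $s<2$.
\item For the Ising chain with $x^2J(x)\to B$, Bhattacharya~\cite{Bha} recently proved the analogue of
the first identity in Corollary~\ref{cor:jump}.
\item For general Ising chains, Wang, Li, Chen and Yao~\cite{WLCY} showed that the comparison of the
domain energy with $\log n$ decides whether there is an ordered phase, and that a logarithmic upper
bound forces a jump. Their criterion transfers to percolation by the random-cluster comparison
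inequalities, so we do not claim the first sentence of Theorem~\ref{thm:main} as new.
\item The isoperimetric criterion of Hartarsky, Severo and Teixeira~\cite{HST} needs a profile growing
faster than $\log n$. M\"onch's finite-size criterion for general kernels~\cite{Monch} needs a graph of
superlinear growth.
\end{itemize}
The new content of Theorem~\ref{thm:main} is the value of $\theta(\beta_c)$, with no pointwise assumption on $J$.

\subsection{Idea of the proof}\label{sec:ideas}

There are four steps. The first gives the lower bound in (a). The other three show that
$\beta\kappa\theta(\beta)^2>1$ forces $\beta>\beta_c$.
\begin{enumerate}
\item \emph{Lower bound.} A long edge on an infinite path needs a long arm at each end. This compares the
model with one whose $\kappa$ is multiplied by $\theta^2$.
\item \emph{Strong nearest-neighbour edges.} If $\beta\kappa>1$, then adding strong nearest-neighbour
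edges produces percolation, uniformly in the kernel. We add the long edges in layers and follow the
number of large clusters per unit length.
\item \emph{Blocks.} If an interval of suitable length is very likely to contain a cluster of density
$\theta$, then its translates dominate the model of Step~2. This is an open condition in $\beta$.
\item \emph{Giant clusters.} Such intervals exist at the percolating parameter itself.
\end{enumerate}

Irregular kernels cause two difficulties. First, a single length $x$ may carry the weight of very many
scales. We must then show that two adjacent large clusters meet along almost $x$ pairs of that length,
although small clusters could lie between them. The separation inequality shows that wide gaps are rare
even next to an interface. Second, if all long edges have nearly resonant lengths, large clusters could
interlace without touching through those edges. We bound the number of such clusters by gluing, merge
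them by a variance estimate, and iterate.

\emph{Adapted results.} Lemma~\ref{lem:sep} and its proof are due to Wu and Yang~\cite{WY}; we only
widen the notion of a large cluster. Section~\ref{sec:lower} combines the idea of~\cite{AN} with the
second moment method for random coverings~\cite{Shepp}. In Section~\ref{sec:strong}, merging clusters at
a rate given by their boundary comes from contraction algorithms (see~\cite{HST}), and counting contacts
with large clusters is inspired by~\cite{DERST}. Section~\ref{sec:block} is an exploration in the style
of~\cite{GM}. The variance estimate in Lemma~\ref{lem:light} is a variant of the argument of~\cite{AKN},
with the cluster weights of~\cite[\S4]{WY}. The use of gluing at the critical parameter
follows~\cite{KN,OAI,Pei}.

\subsection{Organization}
The tools are in Section~\ref{sec:prelim}, and the four steps occupy
Sections~\ref{sec:lower}--\ref{sec:giant}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}
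and the corollaries in Section~\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We absorb $\beta$ into the kernel. Under $\Pp_w$ the pair $\{x,y\}$ is open with
probability $1-e^{-w(x-y)}$, and $\theta(w)$, $T_w$, $\Phi_w$, $\kappa(w)$ have the obvious meaning. The
union of independent configurations with kernels $w$ and $w'$ has kernel $w+w'$. Intervals are intervals
of integers, $\cC(v)$ is the cluster of $v$, and $w^R=w\1_{[-R,R]}$. If $w$ has finite support, then all
clusters are finite almost surely. We use the inequalities of Harris and of van den Berg and
Kesten~\cite{BK} freely.

\paragraph{Gluing.} The next theorem is a joint form of a conjecture of Kozma and Nitzan~\cite{KN}.

\begin{theorem}[{\cite[Proposition~2.1]{OAI}, \cite[Theorem~1]{Gouere}}]\label{thm:glue}
In a finite graph with independent edges of arbitrary probabilities, for all vertices $s,t$ and every
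nonempty vertex set $A$, we have
$\Pp(s\lr A,\ s\lr t)\ge\Pp(s\lr A)\min_{a\in A}\Pp(a\lr t)$.
\end{theorem}

Contracting a set $O$ to $s$ and a set $Z$ to $t$ gives
\begin{align}
\Pp(O\lr Z)&\ge\Pp(O\lr A)\min_{a\in A}\Pp(a\lr Z),\label{eq:G1}\\
\Pp(O\lr A,\ O\nlr Z)&\le\max_{a\in A}\Pp(a\nlr Z).\label{eq:G2}
\end{align}
Both bounds survive conditioning on the states of a fixed set of edges. For finite sets they extend to
$\Z$ by exhaustion.

\paragraph{Separation.} Consider a finite multigraph with independent edges. Fix a class of connected
subgraphs, called \emph{large}, such that any connected subgraph containing a large one is large. We
regard a cluster as a subgraph, with its open edges. Let $D(A,B)$ be the event that there are two distinct
large clusters, the first meeting $A$ and the second meeting $B$. Let $V(S)$ be the event that no large
cluster meets $S$.

\begin{lemma}[separation, {\cite[\S3]{WY}}]\label{lem:sep}
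For all vertex sets $A,B,S$,
\[
\Pp\bigl(D(A,B)\cap V(S)\bigr)\le\Pp(V(S))^{1/3}\,\Pp(D(A,B)).
\]
\end{lemma}
\begin{proof}
In~\cite{WY}, large means having at least $n$ vertices. We repeat their argument to show that only
monotonicity is used. Write $V=V(S)$. For a function $f\ge0$ on vertex sets, put
\[
I=\1_V\max f(X)f(Y),\qquad M=\max\max\{f(X)^2,f(Y)^2\},
\]
where $(X,Y)$ ranges over the pairs witnessing $D(A,B)$ and an empty maximum is $0$. We prove that
$\E I\le\Pp(V)^{1/3}\E M$ for every $f$, by induction on the number of edges with probability in $(0,1)$.
The lemma is the case $f=1$.

The claim is clear if $\Pp(V)\in\{0,1\}$. Otherwise some edge $e$ with probability $p\in(0,1)$ has an
endpoint joined to $S$ by edges of probability one. Subscripts $-$ and $+$ indicate that $e$ is forced
closed or open. Define $a\ge1\ge b$ by $a^3=\Pp(V_-)/\Pp(V)$ and $b^3=\Pp(V_+)/\Pp(V)$, so that
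$(1-p)a^3+pb^3=1$. Let $f'=f/a$ on sets containing an endpoint of $e$ and $f'=f$ on the others, and define
$I',M'$ using $f'$. Then
\[
I_-\le aI'_--(a-1)I_+,\qquad a^2M'_-\le M_-+(a^2-1)M_+ .
\]
For the first bound, all terms vanish off $V_-$. On $V_-$, at most one large cluster of the closed
configuration touches $e$, so $I_-\le aI_-'$. On $V_+$ none does, and $I_-=I'_-=I_+$. For the second
bound, let $X$ belong to a witnessing pair when $e$ is closed. If $X$ touches $e$, then
$a^2f'(X)^2\le M_-$. If not, $X$ still belongs to a witnessing pair when $e$ is open, so
$f'(X)^2\le\min\{M_-,M_+\}$.

Since $(1-p)a\le1$, these bounds and the induction hypothesis give
\begin{align*}
\E I&\le(1-p)a\,\E I'_-+(1-(1-p)a)\E I_+\\
&\le\Pp(V)^{1/3}\Bigl[(1-p)\E M_-+\bigl\{(1-p)(a^2-1)+(1-(1-p)a)b\bigr\}\E M_+\Bigr].
\end{align*}
The term in braces equals $p-(1-b)(a-1)(a-b^2)/(a^2+ab+b^2)$, which is at most $p$.
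\end{proof}

By exhaustion the lemma also holds on $\Z$, for finite sets and kernels of finite support. Write
$h(x,y)=\Pp(D(\{x\},\{y\}))$.

\begin{corollary}[chains]\label{cor:chain}
For each $\theta>0$ there is $B$ such that, if each of $y_0,\dots,y_r$ lies in a large cluster with
probability at least $\theta/2$, then $h(y_0,y_r)\le B\sum_{l=1}^rl^Bh(y_{l-1},y_l)$.
\end{corollary}
\begin{proof}
Lemma~\ref{lem:sep} with $S=\{y_j\}$ gives $h(y_i,y_k)\le B_0(h(y_i,y_j)+h(y_j,y_k))$, where
$1/B_0=1-(1-\theta/2)^{1/3}$. Split off the groups of steps $l\in[2^s,2^{s+1})$ for $s=0,1,\dots$ in turn,
and bisect each group repeatedly. A step in group $s$ receives a factor of at most $B_0^{2s+1}$.
\end{proof}

\paragraph{The two-ghost inequality.} We need the following case of Hutchcroft's
inequality~\cite[\S3]{Hut}. There is a universal $C$ such that, if $w$ has finite support generating $\Z$
and large means having at least $n$ vertices, then
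\begin{equation}\label{eq:ghost}
\sum_xw(x)\,h(0,x)^2\le C/n .
\end{equation}

\paragraph{Elementary facts.} Comparison with a branching process gives $\beta_c>0$. The function
$1-\theta(\beta)=\sum_{X\text{ finite}}\Pp_{\beta J}(\cC(0)=X)$ is lower semicontinuous and nonincreasing,
so $\theta$ is right-continuous. Under (Irr) there is at most one infinite cluster
$\cC_\infty$~\cite{AKN}.

\begin{lemma}\label{lem:size}
If $\theta(w)>0$, then $\liminf_{R\to\infty}\Pp_{w^R}(|\cC(0)|\ge M/T_w(R))\ge\theta(w)$ for every $M$.
\end{lemma}
\begin{proof}
A given set with fewer than $M/T_w(R)$ points meets no open edge longer than $R$ with probability at least
$e^{-2M}$. Hence $\Pp_{w^R}(m\le|\cC(0)|<M/T_w(R))\le e^{2M}\Pp_w(m\le|\cC(0)|<\infty)$. Also
$\lim_R\Pp_{w^R}(|\cC(0)|\ge m)\ge\theta(w)$. Let $R\to\infty$ and then $m\to\infty$.
\end{proof}

\section{The lower bound on the density}\label{sec:lower}

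\begin{proposition}\label{prop:lower}
If $\theta(w)>0$, then $\kappa(w)\theta(w)^2\ge1$.
\end{proposition}
\begin{proof}
Suppose not. Choose $m$ and $\epsilon>0$ with $(\theta_m^2+\epsilon)\kappa(w)<1$, where
$\theta_m=\Pp_w(|\cC(0)|>m)$.

\emph{Step 1: cutting a path into pieces.} Call an edge \emph{long} if its length exceeds $R$, and
\emph{short} otherwise. On a self-avoiding path, put two successive long edges in the same \emph{group}
if fewer than $2m$ short edges separate them. Let $s=\sum_{i<2m}(w^R)^{*i}$, whose total mass is bounded
uniformly in $R$, and let $t=2T_w(R)\sum_xs(x)$. The probability that $0$ and $x$ are the ends of an open
group with at least two long edges is at most $\chi(x)$, where
$\chi=\sum_{k\ge2}(w-w^R)^{*k}*s^{*(k-1)}$. Take $R$ so large that $t<1$ and
$\sum_{k\ge2}kt^{k-1}\le\epsilon$. Almost surely no open group is infinite. Subadditivity of
$x\mapsto\min(|x|,n)$ gives $\Phi_\chi(n)\le\epsilon\Phi_w(n)+O(1)$.

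For $x\ne y$, let $E_{xy}$ be the event that one of the following holds:
\begin{itemize}
\item $\{x,y\}$ is short and open;
\item $\{x,y\}$ is long and open, and edge-disjoint self-avoiding open paths of $m$ short edges start at $x$ and at $y$;
\item $x$ and $y$ are the ends of an open group with at least two long edges.
\end{itemize}
Write $\Pp_w(E_{xy})=1-e^{-\tilde w(x-y)}$. By the BK inequality, $\tilde w$ is a kernel with
$\kappa(\tilde w)\le(\theta_m^2+\epsilon)\kappa(w)<1$.

Put $r=mR$. Say that $E_{xy}$ allows a \emph{jump} between any point within distance $r$ of $x$ and any
point within distance $r$ of $y$. With positive probability, an infinite self-avoiding open path starts at
$0$ with $m$ short edges. Cut it into groups, each extended by $m$ edges at both ends, and single short
edges. This gives an unbounded sequence of jumps from $0$, allowed by distinct events $E_{xy}$ with
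disjoint witnesses.

The probability of leaving $[-n,n]$ in this way can only increase if the events $E_{xy}$ are made
independent. This is the splitting argument of~\cite{BK}. After approximating with finitely many edges and
events, replace the edges one at a time by independent copies, one for each $E_{xy}$. Given all the other
variables, if the escape needs the edge being split, then a chosen escape needs it for just one event,
and that copy is open with the same probability.

So, with independent events, jumps from $0$ reach an unbounded set with positive probability. By
ergodicity, this happens from some point of $[-L,L]$ with probability tending to one as $L\to\infty$.

\emph{Step 2: a trap.} In the independent model, let $E_{xy}$, $x<y$, cover the real interval
$[x-r,y+r]$. The covering intervals of length $\ell$ have intensity $\hat w(\ell)=\tilde w(\ell-2r)$,
$\ell>2r$, and $\kappa(\hat w)<a$ for some $a<1$. Write $\hat\Phi=\Phi_{\hat w}$. The function
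$\hat\Phi(n)-a\log n$ is unbounded below, so there are arbitrarily large $L$ with
\[
\hat\Phi(L)-\hat\Phi(j)\le a\log(L/j)\qquad(1\le j\le L).
\]
Taking $j=L-1$ gives $LT_{\hat w}(L)\le2$.

Let $Z$ count the half-integers in $(L,2L)$ that lie in no covering interval of length at most $L$, and
let $F=\sum_{\ell\le L}\ell\hat w(\ell)$. Then $\E Z=Le^{-F}$. Two points at distance $j$ are both counted
with probability at most $\exp(-2F+\hat\Phi(L)-\hat\Phi(j))$. Hence
\[
\E Z^2\le Le^{-2F}\Bigl(e^{\hat\Phi(1)}L^a+2\sum_{j=1}^L(L/j)^a\Bigr)\le C(\E Z)^2,
\]
and $\Pp(Z>0)\ge1/C$. The same holds in $(-2L,-L)$. With probability bounded below, no covering interval
longer than $L$ has an endpoint in $[-3L,3L]$. By Harris's inequality, the three events occur together
with probability bounded below. On their intersection, if $L>2r$, no sequence of jumps from $[-L,L]$ leaves
$[-2L,2L]$. This contradicts Step~1.
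\end{proof}

\section{Percolation with strong nearest-neighbour edges}\label{sec:strong}

\begin{proposition}\label{prop:strong}
For all $\kappa_0>1$ and $A<\infty$ there is $\Lambda<\infty$ with the following property. If $u$ is a
kernel with $T_u(0)\le A$ and $\Phi_u(n)\ge\kappa_0\log n-A$ for all $n\ge1$, then
$\theta(u+\Lambda\1_{\{\pm1\}})>0$.
\end{proposition}
\begin{proof}
Fix $\eta\in(0,1/4)$ with $(1-\eta)^3(1-3\eta)\kappa_0>(1+\eta)^2$, and put $a=\eta/24$ and
$b=a^2\eta/4$. Let $m_0$ be large in terms of $\kappa_0,\eta,A$, and set
\[
m_{k+1}=m_k^{1+\eta},\qquad\ell_k=\lceil m_k^{1-2\eta}\rceil,\qquad r_k=\log(m_{k+2}/m_{k+1}),\qquad
\Lambda=1+\log m_1 .
\]

\emph{Step 1: layers.} We construct kernels $u_k$ of finite support with $\sum_ku_k\le u$ and
\begin{equation}\label{eq:layer}
\Phi_{u_k}(\ell_k)\ge(1-\eta)^{-2}r_k .
\end{equation}
If $\ell_kT_u(\ell_k)\ge m_k^\eta$, let $u_k$ be a finitely supported part of
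$m_k^{-\eta/2}u\1_{|x|>\ell_k}$ carrying at least half of its mass. These kernels
satisfy~\eqref{eq:layer}, and their sum is at most $\eta u$. Otherwise the hypothesis at
$n=\ell_k/m_k^\eta$ gives
\[
(1-\eta)\sum_{1\le x\le\ell_k}xu(x)\ge(1-\eta)\bigl((1-3\eta)\kappa_0\log m_k-A-1\bigr)
\ge(1-\eta)^{-2}\sum_{i\le k}r_i,
\]
because $\sum_{i\le k}r_i\le(1+\eta)^2\log m_k$. We can therefore take $u_k$ from the unused part of
$(1-\eta)u\1_{|x|\le\ell_k}$, with equality in~\eqref{eq:layer}.

Take independent \emph{layers} of edges. Layer $0$ has kernel $(\Lambda-1)\1_{\{\pm1\}}$, and layer $k+1$
has kernel $w_{k+1}=u_k+m_k^{-b/2}\1_{\{\pm1\}}$. The sum of these kernels is at most
$u+\Lambda\1_{\{\pm1\}}$. Let $\cC_k(v)$ be the cluster of $v$ in layers $0,\dots,k$. Call $v$ a
\emph{$k$-seed} if $|\cC_i(v)|\ge m_i$ for $0\le i\le k$; every vertex is a $(-1)$-seed.

The \emph{density} of a stationary family of finite clusters is the probability that $0$ is the rightmost
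point of one of them. Let $\rho_k$ be the density of the clusters in layers $0,\dots,k$ that contain a
$(k-1)$-seed. We prove by induction that
\begin{equation}\label{eq:rho}
\rho_k\le1/m_{k+1}.
\end{equation}
By mass transport, \eqref{eq:rho} implies that $0$ is a $(k-1)$-seed but not a $k$-seed with probability at most
$m_k\rho_k\le m_k^{-\eta}$. Since $\sum_{i\ge j}m_i^{-\eta}\le2m_j^{-\eta}<1$, the proposition follows.

For $k=0$, \eqref{eq:rho} holds by the choice of $\Lambda$. Assume that it holds up to $k$.

\emph{Step 2: large sets contain seeds.} We claim that for $g\ge1$ and every set $S$ with $|S|\ge g/2$,
\begin{equation}\label{eq:noseed}
\Pp(S\text{ contains no $k$-seed})^{1/3}\le\epsilon_0g^{-a},
\end{equation}
where $\epsilon_0\to0$ as $m_0\to\infty$, uniformly in $k$ and $u$. The probability is at most
$2m_0^{-\eta}$. It suffices to bound it also by $Cn^{-\eta/4}$, where $n=|S|$ and $C=C(A)$, and to take the
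geometric mean of the two bounds.

We may assume $n\ge m_0^4$. Let $j\le k$ be maximal with $m_j\le n^{1/4}$, and let $Y$ count the points of
$S$ that are not $j$-seeds. Then $\E Y\le n/4$. Let $\cC^*(v)$ be the largest of the sets $\cC_i(v)$,
$i\le j$, with fewer than $m_j$ points, or the empty set if there is none. If opening a closed edge turns
$v$ into a $j$-seed, then the edge has an endpoint $y$ with $y\in\cC^*(v)$ and $v\in\cC^*(y)$. So one edge
changes $Y$ by at most $2m_j$. Moreover, the probabilities of the closed edges that can affect a given $v$
sum to at most $Cm_j$. The Efron--Stein inequality gives $\operatorname{Var}Y\le Cnm_j^2$, whence
$\Pp(Y\ge n/2)\le Cn^{-1/2}$.

If $j<k$, Markov's inequality shows that $S$ contains $n/2$ or more $j$-seeds that are not $k$-seeds with
probability at most $4m_{j+1}^{-\eta}\le4n^{-\eta/4}$. This proves~\eqref{eq:noseed}.

\emph{Step 3: interfaces are sharp.} Fix $s\in[0,1]$, and consider layers $0,\dots,k$ together with a
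layer of kernel $sw_{k+1}$. Call a cluster large if it contains a $k$-seed. This is an increasing property
of the cluster, viewed as a multigraph whose edges remember their layers, so Lemma~\ref{lem:sep} applies.
Call a vertex \emph{labelled} if its cluster is large.

For $x\ge1$, an \emph{$x$-change of width $i$} at $v$ occurs if $v$ and $v+ix$ lie in distinct large
clusters and none of $v+x,\dots,v+(i-1)x$ is labelled. Let $\gamma_x(g)$ be the probability of an
$x$-change of width at most $g$ at $0$, and let $\Gamma_x=\gamma_x(\infty)$. Note that
$\gamma_x(1)=h(0,x)$. We claim that
\begin{equation}\label{eq:sharp}
\gamma_x(g)\ge(1-\eta g^{-a})\Gamma_x\qquad(x,g\ge1).
\end{equation}

Let $n=g+\lceil g/2\rceil$, $g^+=g+\lceil g/4\rceil$, $W=\{0,x,\dots,nx\}$ and
$S=\{(n-g)x,\dots,gx\}$. Then $|S|\ge g/2$. The set $W$ contains at most one change of width greater than
$g$, and such a change implies $D(W,W)\cap V(S)$. Each width in $(g,g^+]$ fits into $W$ in at least $g/4$
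positions. On $D(W,W)\setminus V(S)$, the set $W$ contains a change of width at most $g$.
Lemma~\ref{lem:sep} and~\eqref{eq:noseed} therefore give
\[
\tfrac g4\bigl(\gamma_x(g^+)-\gamma_x(g)\bigr)\le\Pp(D(W,W)\cap V(S))
\le2\epsilon_0g^{-a}\,\Pp(D(W,W)\setminus V(S))\le4\epsilon_0g^{1-a}\gamma_x(g).
\]
Thus $\gamma_x(g^+)\le(1+16\epsilon_0g^{-a})\gamma_x(g)$. Since $g^+\ge5g/4$, iteration
proves~\eqref{eq:sharp}.

\emph{Step 4: residue classes.} Let $\rho=\rho(s)$ be the density of large clusters, and write $m=m_k$
and $\ell=\ell_k$. We claim that
\begin{equation}\label{eq:classes}
\Gamma_1\le m^b\rho\quad\Longrightarrow\quad\Gamma_x\ge(1-\eta)\min(x,\ell)\rho\quad\text{for all }x\ge1.
\end{equation}

Put $g=\lceil m^\eta\rceil$, $g'=\lceil m^{a\eta/2}\rceil$ and $N=3\ell g\le12m^{1-\eta}$. The
$1$-changes cut the labelled vertices into \emph{runs}, whose last points have density $\Gamma_1$. A large
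cluster has at least $m$ points. So the large clusters having no run of $N$ or more points have density at
most $\Gamma_1N/m$. In every other large cluster, \emph{choose} the last point of its last such run,
provided that the change at this point has width at most $g'$. By~\eqref{eq:sharp},
\[
\Pp(0\text{ is chosen})\ge\rho-(12m^{-\eta}+m^{-2b})\Gamma_1 .
\]

Let $q=\min(x,\ell)$. There are sets $S_1,\dots,S_q\subset(-N,0]$, each with at least $g$ points, such
that no residue class modulo $x$ meets two of them. Indeed, if $x\le3\ell$, then every class has at least
$g$ points in $(-N,0]$. If $x>3\ell$, then every class has at most $g$ points there, and we can collect
classes greedily into at least $\ell$ sets with sizes in $[g,2g)$.

If $0$ is chosen, then $D(\{0\},[1,g'])$ occurs and all labelled points of $(-N,0]$ lie in $\cC(0)$. Since
$\Pp(D(\{0\},[1,g']))\le g'\Gamma_1$, Lemma~\ref{lem:sep} gives
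$\Pp(0\text{ is chosen},\,V(S_i))\le g^{-a}g'\Gamma_1$. Finally, whenever a large cluster meets a residue
class, there is an $x$-change at its last point in that class. By mass transport,
\[
\Gamma_x\ge\sum_{i=1}^q\Pp\bigl(0\text{ is chosen},\,V(S_i)^c\bigr)
\ge q\bigl(\rho-(12m^{-\eta}+m^{-2b}+2m^{-a\eta/2})\Gamma_1\bigr),
\]
which proves~\eqref{eq:classes}.

\emph{Step 5: merging.} The $k$-seeds do not depend on layer $k+1$. As $s$ increases, a new edge lowers
the number of large clusters by one if it joins two of them, and otherwise leaves that number unchanged.
Applying this in a long interval and dividing by its length gives
\[
\rho(s)=\rho(0)-\int_0^s\sum_{x\ge1}w_{k+1}(x)\,h_t(0,x)\,dt,
\]
where $h_t$ is $h$ at parameter $t$.

By~\eqref{eq:sharp}, $h_t(0,x)\ge(1-\eta)\Gamma_x$. If $\Gamma_1>m^b\rho(t)$, the term $x=1$ is at least
$(1-\eta)m^{b/2}\rho(t)\ge r_k\rho(t)$. Otherwise the sum is at least $r_k\rho(t)$, by~\eqref{eq:layer}
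and~\eqref{eq:classes}. Hence $\rho_{k+1}=\rho(1)\le e^{-r_k}\rho(0)\le e^{-r_k}\rho_k\le1/m_{k+2}$.
\end{proof}

\section{A criterion on blocks}\label{sec:block}

For an interval $I$, let $G(I)$ be the largest cluster of the configuration restricted to $I$, with ties
broken by the leftmost point. Given $L$, put $B_i=[iL,(i+1)L)$ and $G_i=G(B_i)$. Blocks $i$ and $i+1$ are
\emph{linked} if $G_i\lr G_{i+1}$ inside $B_i\cup B_{i+1}$.

\begin{proposition}\label{prop:block}
Let $\theta_0\in(0,1]$, $\kappa_0>\theta_0^{-2}$ and $A<\infty$. There is $\epsilon>0$ such that
$\theta(w)>0$ whenever the following hold for some $L$.
\begin{enumerate}
\item[(B1)] Some kernel $u\le w$, vanishing on $(-2L,2L)$, satisfies $LT_u(0)\le A$ and
$\Phi_u(nL)\ge\kappa_0\log n-A$ for all $n\ge1$.
\item[(B2)] Blocks $0$ and $1$ are linked with probability at least $1-\epsilon$, and for every
$S\subset B_0$ we have $\Pp_w(|G_0\cap S|\ge\theta_0|S|-\epsilon L)\ge1-\epsilon$.
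\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\delta>0$ small enough that $\bar\kappa=(1-\delta)(\theta_0^2-6\delta)\kappa_0>1$. For $|k|\ge2$
put $o_k(x)=|(B_0+x)\cap B_k|$ and
\[
W_k=\sum_xu(x)\bigl(\theta_0^2o_k(x)-3\delta L\bigr)_+,\qquad\bar u(k)=(1-\delta)W_k,
\]
and let $\bar u(\pm1)=0$. For each $x\ge2L$, at most two of the $o_k(x)$ are nonzero. They sum to $L$, and
the corresponding $k$ satisfy $k\ge2$ and $kL>x-L$. Hence $T_{\bar u}(0)\le A$ and
$\Phi_{\bar u}(n)\ge\bar\kappa\log n-2A$. Take $\Lambda$ from Proposition~\ref{prop:strong} for
$\bar\kappa$ and $2A$, and put $\zeta=e^{-\Lambda}/2$. Below, $o(1)$ refers to $\epsilon\to0$ and is
uniform in $w$ and $L$.

Let $\sigma_i$ be the configuration inside $B_i$. Call it \emph{good} if the following two conditions hold:
\begin{itemize}
\item $|G_i\cap S|\ge\theta_0|S|-2\delta L$ for all initial and final segments $S$ of $B_i$;
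\item given $\sigma_i$, each of the two links of block $i$ fails with probability at most $\sqrt\epsilon$.
\end{itemize}
Apply (B2) to the segments of lengths $\lceil l\delta L\rceil$, $l\le1/\delta$, and use Markov's
inequality for the links. This shows that $\sigma_i$ is good with probability $1-o(1)$.

Between nonadjacent blocks, thin the edges so that their kernel is $u$. Suppose that $\sigma_0$ is good,
reveal it, and declare block $0$ \emph{reached}. Repeatedly test an untested pair $(i,j)$ with $i$ reached
and $j$ not, in an order that leaves no such pair waiting forever.
\begin{itemize}
\item If $|i-j|\ge2$, the test succeeds when $\sigma_j$ is good and an open edge joins $G_i$ to $G_j$.
\item If $|i-j|=1$, it succeeds when $\sigma_j$ is good, the blocks are linked, and an independent coin
with failure probability $\zeta$ succeeds.
\end{itemize}
After a success, declare $j$ reached and reveal $\sigma_j$. After a failure, reveal only that the test failed.

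Condition on the history. The edges between two blocks that have not been tested together keep their law. If $j$ is not reached, the
law of $\sigma_j$ is weighted by the product of the failure probabilities of the earlier tests involving
$j$. This product lies in $[\zeta^2e^{-2A},1]$, so no probability increases by more than the factor
$\zeta^{-2}e^{2A}$. In particular, a test with $|i-j|=1$ fails with conditional probability at most
$\zeta+o(1)\le e^{-\Lambda}$.

Now let $k=j-i$ with $|k|\ge2$. Let $E_x$ be the event that $\sigma_j$ is good and
$|(G_i+x)\cap G_j|\ge\theta_0^2o_k(x)-3\delta L$. Since $\sigma_i$ is good, (B2) applied to
$(G_i+x)\cap B_j$ shows that $E_x$ has conditional probability $1-o(1)$. Put
$W=\sum_xu(x)(\theta_0^2o_k(x)-3\delta L)_+\1_{E_x}$, so that $0\le W\le W_k\le A$. By concavity, the test
succeeds with conditional probability at least
\[
\E[1-e^{-W}\mid\text{history}]\ge(1-o(1))(1-e^{-W_k})\ge1-e^{-(1-\delta)W_k}.
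\]
So the reached set dominates the cluster of $0$ for the kernel $\bar u+\Lambda\1_{\{\pm1\}}$, and is
infinite with positive probability. The clusters $G_i$ of all reached blocks are connected to each other.
\end{proof}

\section{Giant clusters at a percolating parameter}\label{sec:giant}

In this section $w$ satisfies (Irr), $\theta=\theta(w)>0$, and $T,\Phi$ refer to $w$. Put
$\tau_Q(v)=\Pp_w(0\lr v\text{ in }[-Q,Q])$.

\begin{definition}\label{def:solid}
A sequence of integers $R\to\infty$ is \emph{$c$-solid} if, along it,
\begin{enumerate}
\item[(S1)] $\tau_{R/2}(v)\ge c$ for all $|v|\le cR$, once $R$ is large;
\item[(S2)] $\liminf_R\Pp_{w^R}(0\lr[-MR,MR]^c)\ge\theta$ for every $M$.
\end{enumerate}
\end{definition}

\begin{lemma}[giant cluster]\label{lem:giant}
For all $c,\epsilon>0$ there is $M_0$ with the following property. Let $R$ run through a $c$-solid
sequence, and let $L=L(R)$ be such that $L/R$ is bounded and at least $M_0$. Then \textup{(B2)} holds with
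$\theta_0=\theta$ for all large $R$.
\end{lemma}
\begin{proof}
Let $I=[0,n)$ with $n\in\{L,2L\}$. In the first two steps we use the kernel $w^R$.

\emph{Step 1: two crossings meet.} Let $O,O'\subset[0,z]$, where $z+3kR<n$. Put $I_i=[0,z+3iR]$ and
$A_i=(z+(3i-2)R,\,z+(3i-1)R]$. By (S1) and Harris's inequality, any two points of $A_i$ are connected
inside $I_i\setminus I_{i-1}$ with probability at least some $c'=c'(c)>0$.

Condition on the edges inside $I_{i-1}$, and consider connections inside $I_i$. Let $p$ be the conditional
probability that $O'\lr A_i$. By~\eqref{eq:G1}, each point of $A_i$ is connected to $O'$ with probability
at least $c'p$. By~\eqref{eq:G2}, the event $\{O\lr A_i,\ O'\lr A_i,\ O\nlr O'\}$ then has probability at
most $\min(p,1-c'p)\le1/(1+c')$. No edge can jump over $A_i$, so
\begin{equation}\label{eq:twoarm}
\Pp_{w^R}(\text{inside $I$, both $O$ and $O'$ reach $I\setminus I_k$, but }O\nlr O')\le(1+c')^{-k}.
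\end{equation}
The mirror image of this bound also holds.

\emph{Step 2: typical pairs are connected.} Let $O_-=[0,R)$ and $O_+=[n-R,n)$, and let $q$ be the
probability that $O_-\nlr O_+$ inside $I$. A path from $0$ to $[-2n,2n]^c$ reaches distance $n-R$ inside
$(-n,n)$, and it crosses $[n,2n)$ or $(-2n,-n]$. These events are independent, so (S2) gives
$\theta-o(1)\le(\theta+o(1))(1-q^2)$. Thus $q\to0$.

Let $x,y\in I$ be at distance more than $(3k+2)R$ from the ends of $I$. By (S2) and Harris's inequality,
with probability at least $\theta^2-o(1)$ we have $O_-\lr O_+$ and each of $x,y$ is connected to distance
more than $3kR$, all inside $I$. We now use~\eqref{eq:twoarm} five times, discarding the exceptional
events. If $x$ reaches this distance on its right, it is connected to $O_-$. So in either case it reaches
this distance on its left, and is then connected to $O_+$. The same holds for $y$. Since both reach $O_+$,
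they are connected to each other. Hence
\[
\Pp_w(x\lr y\text{ in }I)\ge\theta^2-5(1+c')^{-k}-o(1).
\]

\emph{Step 3: conclusion.} The covariance of $\1_{x\in\cC_\infty}$ and $\1_{y\in\cC_\infty}$ tends to zero
as $|x-y|\to\infty$. So $\E\bigl||\cC_\infty\cap S|-\theta|S|\bigr|=o(n)$, uniformly in $S\subset I$. The
expected number of pairs in $I$ that share a finite cluster is $o(n^2)$.

Take $k$ and then $M_0$ large. By Step~2, the expected number of pairs in $\cC_\infty\cap I$ that are not
connected inside $I$ is then an arbitrarily small multiple of $n^2$. So, with probability as close to one
as we wish, $G(I)$ contains all but an arbitrarily small fraction of $\cC_\infty\cap I$. For $I=B_0$ this
gives the second part of (B2). For $I=B_0,B_1,B_0\cup B_1$ it shows that $G(B_0\cup B_1)$ meets both $G_0$
and $G_1$, which gives the first part.
\end{proof}

We now give two sources of solid sequences. Call $R$ \emph{$(\alpha,A)$-light} if
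$\Phi(R)-\Phi(j)\le A(R/j)^\alpha$ for all integers $1\le j\le R$.

\begin{lemma}[light scales]\label{lem:light}
There is $\alpha=\alpha(\theta)\in(0,1)$ such that, for each $A\ge1$, every sequence of $(\alpha,A)$-light
integers tending to infinity is $c$-solid, with $c=c(\theta,A)>0$.
\end{lemma}
\begin{proof}
Taking $j=\lfloor R/2\rfloor$ gives $RT(R)\le6A$, so (S2) follows from Lemma~\ref{lem:size}. For (S1),
put $c_0=\theta^2/8$ and consider the statement
\[
P(\lambda):\qquad\tau_{R/\sqrt\lambda}(v)\ge c_0\quad\text{for all }|v|\le R/\lambda .
\]
Uniqueness gives $\Pp_w(0\lr1)\ge\theta^2$, so $P(R)$ holds for large $R$. We shall show that $P(\lambda)$
implies $P(\lambda^{1/3})$ when $\lambda_0\le\lambda\le R$, for some $\lambda_0=\lambda_0(\theta,A)\ge64$.
Iteration then gives $P(\lambda)$ for some $\lambda\in[4,\lambda_0]$, which is (S1). Assume $P(\lambda)$.
The constants $C_1,C_2$ below depend only on $\theta$.

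\emph{Step 1: few clusters carry the volume.} Let $N=C_1A\lambda^\alpha$. We claim that
\begin{equation}\label{eq:few}
\Pp_w\bigl(\text{the cluster of $0$ in $[-Q,Q]$ has at least $Q/N$ points}\bigr)\ge\theta/2
\end{equation}
whenever $R/\lambda^{1/3}\le Q\le R/2$.

Fix $k$ with $(1-c_0)^k\le\theta/4$. Put $j=\lfloor R/\lambda\rfloor$ and $q=\lfloor Q/(3k+2)\rfloor$; then
$q\ge R/\sqrt\lambda$ if $\lambda_0$ is large. For $i\le k$, let $I_i=[-(3i+1)q,(3i+1)q]$ and
$Z_i=\{\pm3iq\}$, and let $A_i$ be the set of points within distance $j$ of $Z_i$. By $P(\lambda)$, each
point of $A_i$ is connected to $Z_i$ inside $I_i\setminus I_{i-1}$ with probability at least $c_0$.
Condition successively on the edges inside $I_{i-1}$ and use~\eqref{eq:G2}. For $o\in I_0$ this gives
\begin{equation}\label{eq:miss}
\Pp_w(o\lr A_i\text{ and }o\nlr Z_i\text{ inside }I_i,\text{ for all }1\le i\le k)\le\theta/4 .
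\end{equation}

Let $\mathcal S$ consist of $Z_1,\dots,Z_k$ and of all $y$ that have an open edge $\{y,y'\}$ with
$|y|<3iq-j$ and $|y'|>3iq+j$ for some $1\le i\le k$. Then
$\E|\mathcal S|\le2k(1+\Phi(R)-\Phi(j))\le6kA\lambda^\alpha$. If $o\in\cC_\infty$ and $o\nlr\mathcal S$
inside $I_k$, then the event in~\eqref{eq:miss} occurs. So each $o\in I_0$ is connected to $\mathcal S$
inside $I_k$ with probability at least $3\theta/4$.

The clusters in $I_k$ that meet $\mathcal S$ and have fewer than $Q/N$ points have expected total size at most
$\E|\mathcal S|\,Q/N$. This is at most $\theta|I_0|/4$ if $C_1$ is large. Hence, for some $o\in I_0$, the
cluster of $o$ in $I_k$ has at least $Q/N$ points with probability at least $\theta/2$. Since
$I_k\subset o+[-Q,Q]$, this proves~\eqref{eq:few}.

\emph{Step 2: short sums.} Let $Q=\lceil R/\lambda^{1/3}\rceil$, $p_0=\theta/(12N)$ and
$E=\{e:\tau_Q(e)\ge p_0\}$. The set $E$ is symmetric and contains $0$ and $1$. By~\eqref{eq:few},
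$\sum_e\tau_Q(e)\ge\theta Q/(2N)$, so $|E|\ge\theta Q/(4N)$.

Let $e^*=\max E\ge|E|/3$. The image of $E$ in $\Z/e^*\Z$ generates this group and has at least $|E|/3$
elements. In the Cayley graph that it defines, the unit balls around every third vertex of a geodesic are
disjoint. So the diameter is at most $9e^*/|E|\le36N/\theta$. After correcting by multiples of $e^*$, we
can write every $v\in[-Q,Q]$ as
\[
v=e_1+\dots+e_r,\qquad e_l\in E,\qquad r\le84N/\theta .
\]
Fix such a $v$, and put $s_l=e_1+\dots+e_l$.

\emph{Step 3: merging.} Let $K=\lceil N^{C_2}\rceil\ge r$ and $Q'=4KQ$. Once $C_2$ is fixed, we take
$\alpha=1/(7C_2)$. Then $3Q'\le R/\lambda^{1/6}\le R/2$ if $\lambda_0$ is large.

Work inside $[-2Q',2Q']$, and call a cluster large if it has at least $n=Q'/N$ points. By~\eqref{eq:few},
each point of $[-Q',Q']$ lies in a large cluster with probability at least $\theta/2$. Put
$U=\sum_X\min(|X|/n,1)$, the sum being over clusters. Then $0\le U\le5N$, and $U$ is a decreasing function
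of the configuration.

Fix $l$. For $0\le i<K$ let $x_i=3iQ+s_{l-1}$ and $y_i=3iQ+s_l$, and let $F_i$ be the event that
$x_i\lr y_i$ inside $x_i+[-Q,Q]$. These events are independent, with a common probability $p\ge p_0$. Let
$U_i$ be the value of $U$ after an open edge $\{x_i,y_i\}$ is added. Then $U_i$ is decreasing, $U_i=U$ on
$F_i$, and $\E[U-U_i]\ge h(x_i,y_i)$. Harris's inequality gives $\E[U\1_{F_i}]\le p\,\E U_i$. Summing over
$i$ and using the Cauchy--Schwarz inequality, we get
\[
p\sum_ih(x_i,y_i)\le\E\Bigl[U\sum_i(p-\1_{F_i})\Bigr]\le5N\sqrt{Kp}.
\]

This holds for each $l$. By Corollary~\ref{cor:chain}, some $i$ satisfies
\[
h(3iQ,3iQ+v)\le5BNr^{B+1}(Kp_0)^{-1/2}\le\theta^2/8,
\]
provided that $C_2$ is large. Both of these points lie in large clusters with probability at least
$\theta^2/4$. So they are connected with probability at least $c_0$, and $\tau_{3Q'}(v)\ge c_0$. This
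proves $P(\lambda^{1/3})$.
\end{proof}

\begin{lemma}[decreasing tails]\label{lem:dec}
If $w$ satisfies \textup{(Dec)}, then the sequence of all positive integers is $c$-solid for some $c>0$.
\end{lemma}
\begin{proof}
\emph{Step 1: connections in the truncated model.} We claim that for every $M\ge1$,
\begin{equation}\label{eq:global}
\liminf_{R\to\infty}\min_{|v|\le MR}\Pp_{w^R}(0\lr v)\ge\theta^2 .
\end{equation}
Fix $M'$. Under $\Pp_{w^R}$, call a cluster large if it has at least $M'/T(R)$ points. Suppose that (Dec)
holds from $n_0$ on, and let $r$ be maximal with $R/K^r\ge n_0$. For $1\le i\le r$, the lengths in
$(R/K^i,R/K^{i-1}]$ have total weight at least $2^{i-1}T(R)$. By~\eqref{eq:ghost}, one of them, say $x_i$,
has $h(0,x_i)\le C(2^iM')^{-1/2}$. The elements of a fixed finite generating subset of the support of $w$ obey the
same bound with $i=r$, since $T(R)\le2^{-r}T(0)$.

Expanding greedily, write $v\in[-MR,MR]$ as a sum of at most $MK^2$ terms $\pm x_i$ for each
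$i=1,\dots,r$ in turn, followed by a bounded number of these generators. Along the resulting chain the
bounds on $h$ decay geometrically. Lemma~\ref{lem:size} and Corollary~\ref{cor:chain} give
$h(0,v)\le C'/\sqrt{M'}$ for large $R$, where $C'$ does not depend on $M'$ or $R$. Both $0$ and $v$ lie in large
clusters with probability at least $\theta^2-o(1)$. Letting $M'\to\infty$ proves~\eqref{eq:global}.

If $v>(2M+2)R$, then $0\lr v$ implies two independent connections to distance more than $MR$. So
\eqref{eq:global} implies (S2).

\emph{Step 2: locality.} Define $w^s$ for real $s\ge0$ by linear interpolation between integers, and put
$c_1=\theta^2/2$. For large $Q$, the probability $\Pp_{w^s}((-\infty,0]\lr[Q,\infty))$ is continuous in
$s$, vanishes at $s=0$, and exceeds $c_1$ at $s=Q$. Choose $s\le Q$ at which it equals $c_1$. Then
$s\to\infty$ as $Q\to\infty$, because finite-range models have only finite clusters.

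Let $H=[-\lceil s\rceil,\lceil s\rceil]$. By~\eqref{eq:global}, $\Pp_{w^s}(0\lr x)\ge c_1$ for all
$x\in H$. If $0\le v\le Q$, then every crossing from $(-\infty,0]$ to $[Q,\infty)$ meets both $H$ and
$v+H$. Two applications of~\eqref{eq:G1} give
\[
\Pp_{w^s}(v\lr0)\ge c_1\Pp_{w^s}(v\lr H)\ge c_1^2\,\Pp_{w^s}(H\lr v+H)\ge c_1^3 .
\]
On the other hand, a path from $0$ to $[-3kQ,3kQ]^c$ crosses $k$ translates of $[0,Q]$, spaced $3Q$ apart,
on one side of the origin. These crossings are independent, so such a path exists with probability at most
$2c_1^k$. Since $c_1\le1/2$, the choice $k=5$ gives $\tau_{15Q}(v)\ge c_1^3/2$ for $|v|\le Q$. Taking
$Q=\lfloor R/30\rfloor$ proves (S1).
\end{proof}

\section{The choice of scales and the proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{lemma}[choice of scales]\label{lem:scales}
Let $w$ satisfy \textup{(Irr)} and $\theta(w)>0$, and let $1<\kappa_0<\kappa(w)$. Assume that
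$\kappa(w)<\infty$, or \textup{(Gap)}, or \textup{(Dec)}. Then there are $A,c>0$ with the following
property. For every $M_0\ge1$ there are a $c$-solid sequence of integers $R$, and integers $L=L(R)$
satisfying \textup{(B1)}, such that $L/R$ is bounded and at least $M_0$.
\end{lemma}
\begin{proof}
Write $T=T_w$, $\Phi=\Phi_w$ and $f(j)=\Phi(j)-\kappa_0\log j$ for integers $j\ge1$. Then
$f(j)\to\infty$. Suppose that
\begin{equation}\label{eq:forward}
f(j)\ge f(L)\quad\text{for all }j\ge L,\qquad\text{and}\qquad LT(L)\le2\kappa_1 .
\end{equation}
Then $u=w\1_{|x|\ge2L}$ satisfies (B1) with $A=A(\kappa_0,\kappa_1)$, because
$\Phi_u(nL)\ge\Phi(nL)-\Phi(2L)\ge\Phi(nL)-\Phi(L)-2\kappa_1$.

\emph{The cases $\kappa(w)<\infty$ and \textup{(Gap)}.} Take $\alpha$ from Lemma~\ref{lem:light}. We first
find a constant $\kappa_1$ and pairs $(n,L)$, with $L/n\to\infty$, such that $L$ minimizes $f$ on
$[L,\infty)$ and
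\begin{equation}\label{eq:past}
\Phi(L)-\Phi(j)\le\kappa_1\log(L/j)\quad(n\le j\le L),\qquad\Phi(n)\le(L/n)^{\alpha/2}.
\end{equation}

If $\kappa(w)<\infty$, take $\kappa_1>\kappa(w)$ and $n=1$. The function $\Phi(j)-\kappa_1\log j$ is
unbounded below, so there are arbitrarily large $L'$ at which it attains its minimum over $[1,L']$. Let
$L$ minimize $f$ on $[L',\infty)$. The first bound in~\eqref{eq:past} holds for $j\ge L'$ by the choice of
$L$, and then for $j\le L'$ by the choice of $L'$.

Under (Gap), take $\kappa_1=\kappa_0$, $k>2/\alpha$, and large $n$ with $nT(n)\Phi(n)^k\le1$. Let $L$
minimize $f$ on $[n,\infty)$, and put $n'=\lfloor n\Phi(n)^k\rfloor$. Since $\Phi(n')\le\Phi(n)+1$ and
$\Phi(L)\ge\Phi(n)$, the inequality $f(L)\le f(n')$ gives $L\ge n'/e$. As $\Phi(n)\to\infty$, this
proves~\eqref{eq:past}.

In both cases, taking $j=L-1$ in~\eqref{eq:past} completes the proof of~\eqref{eq:forward}. Now let
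$i=\lfloor L/M_0\rfloor$, and let $R$ minimize $\Phi(j)-2\kappa_1\log j$ on $[n,i]$. Then
\[
2\kappa_1\log(i/R)\le\Phi(i)-\Phi(R)\le\kappa_1\log(L/R),
\]
so $R\ge i^2/L\ge L/(4M_0^2)$. For $n\le j\le R$ we have $\Phi(R)-\Phi(j)\le2\kappa_1\log(R/j)$. For $j<n$
we must add $\Phi(n)$, which is at most $(R/j)^\alpha$ once $L/n$ is large. So $R$ is
$(\alpha,1+2\kappa_1/\alpha)$-light. Lemma~\ref{lem:light} gives a constant $c$ that does not depend on
$M_0$.

\emph{The case \textup{(Dec)}.} By Lemma~\ref{lem:dec} we may take $R=\lfloor L/M_0\rfloor$, so we only
need arbitrarily large $L$ satisfying (B1). Suppose that $f(n+1)<f(n)$ for infinitely many $n$. For such
an $n$, a minimizer $L$ of $f$ on $[n,\infty)$ has $f(L)\le f(L-1)$, and so satisfies~\eqref{eq:forward}
with $\kappa_1=\kappa_0$. Otherwise $T(j)\ge\kappa_0\log(1+1/j)$ for all large $j$. Then every large $L$
satisfies (B1), with $u$ defined by $T_u(j)=\min\{T(j),\kappa_0\log(1+1/(2L))\}$.
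\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Note that $\kappa(\beta J)=\beta\kappa$. If $\kappa=0$, then Proposition~\ref{prop:lower} gives
$\beta_c=\infty$.

Let $\kappa>0$. By (Irr), consecutive integers are joined by a path of bounded diameter whose steps lie in
the support of $J$. So the middle part of a long interval is connected inside that interval by such paths,
and every other point can be moved into the middle part by repeating one step. Fix $L$ such that
intervals of lengths $L$ and $2L$ are connected in this sense, and fix $\beta_1$ with $\beta_1\kappa>2$.
Then $u=\beta_1J\1_{|x|\ge2L}$ satisfies (B1) with $\kappa_0=2$ and some $A$. For large $\beta$, the kernel
$\beta J$ satisfies (B2) with $\theta_0=1$. Proposition~\ref{prop:block} gives $\beta_c<\infty$.

If also $\kappa<\infty$, then Proposition~\ref{prop:lower} and right-continuity give
$\beta_c\kappa\,\theta(\beta_c)^2\ge1$.

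For both (a) and (b), it remains to rule out that $w=\beta_cJ$ has $\theta=\theta(w)>0$ and
$\kappa(w)\theta^2>1$. Suppose it does, and choose $\theta^{-2}<\kappa_*<\kappa_0<\kappa(w)$. Take $A$ and
$c$ from Lemma~\ref{lem:scales}, then $\epsilon$ from Proposition~\ref{prop:block} for
$(\theta,\kappa_*,A)$, and then $M_0$ from Lemma~\ref{lem:giant} for $(c,\epsilon/2)$. We obtain an $L$ for
which $w$ satisfies (B1) with $\kappa_0$, and (B2) with $\epsilon/2$.

Condition (B2) involves finitely many events, each depending on finitely many edges. So for $t<1$ close to
$1$, the kernel $tw$ satisfies (B1) with $\kappa_*$ and (B2) with $\epsilon$. Then $\theta(t\beta_c)>0$,
contrary to the definition of $\beta_c$.
\end{proof}

\section{The corollaries, and the role of the hypotheses}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
If the index is $-a$, then $\limsup_nT(Kn)/T(n)\le CK^{-a}$, so (Dec) holds and Theorem~\ref{thm:main}
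applies. In the example, $T(n)\asymp\ell(n)/n$ by Karamata's theorem. Hence $nT(n)\to\infty$ and
$\kappa=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jump}]
If $nT(n)\to B$, then $\kappa=B$. For the second kernel, $\Phi(n)=\log k!+O(\log k)$ when
$k!\le n\le(k+1)!$, so $\kappa=1$.
\end{proof}

\begin{remark}[use of the hypotheses]
Sections~\ref{sec:lower}--\ref{sec:block} apply to all kernels. Condition (Irr) is used for uniqueness, to
generate $\Z$ in Lemmas~\ref{lem:light} and~\ref{lem:dec}, and for $\beta_c<\infty$. Conditions (Dec) and
(Gap) serve only to produce a solid scale a bounded factor below a scale satisfying (B1). When
$\kappa<\infty$, the definition of $\kappa$ supplies both scales, which is why (a) needs no further
hypothesis.
\end{remark}

\begin{remark}[the remaining case]\label{rem:open}
The natural conjecture is that $\theta(\beta_c)=(\beta_c\kappa)^{-1/2}$ for every kernel with (Irr) and
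$\kappa>0$. Theorem~\ref{thm:main} leaves open the kernels with $\kappa=\infty$ that satisfy neither (Dec)
nor (Gap), such as $J(\pm k!)=k/k!$. Over long ranges of scales these models can resemble a lattice of
dimension two or more, and our arguments do not produce giant clusters in intervals for them.
\end{remark}

{\small\raggedright
}

\end{document}
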